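\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, amsfonts}

\newcommand{\rr}{\ensuremath{\mathbb{R}}}
\newcommand{\zz}{\ensuremath{\mathbb{Z}}}
\newcommand{\df}{\ensuremath{\partial}}
\newcommand{\faces}{\ensuremath{\mathcal{F}}}
\newcommand{\boxes}{\ensuremath{\mathcal{B}}}
\newcommand{\verts}{\ensuremath{\mathcal{V}}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Vol}{\operatorname{Vol}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Distortion of Satellite Knots]{The Distortion of a Satellite
Knot and the Complexity of its Companion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the Gromov distortion of a cable, a Whitehead double,
  or a more general satellite of a knot is bounded below, up to a
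  logarithmic factor, by the presentation length of the group of that
  knot, and hence by its volume.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The distortion of a closed curve in $\rr^3$ compares distances along
the curve with distances in space. Ever since Gromov \cite{bib:Gr}
proposed minimizing it over a knot type, the difficulty has been to
find lower bounds. Denne and Sullivan \cite{bib:DS} proved that a
nontrivial knot has distortion at least $5\pi/3$. Pardon
\cite{bib:Pa} showed that distortion is unbounded, by giving the lower
bound $\min(p,q)/160$ for the $(p,q)$ torus knot. Gromov and Guth
\cite{bib:GG} obtained a bound from the volumes and Cheeger constants
of branched covers, and Blair, Campisi, Taylor, and Tomova
\cite{bib:BCTT} obtained one from bridge number and bridge distance.
The last three arguments all work by limiting how much of the curve
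can lie in a ball. As a plat can be stretched out along a line, none
of them gives a growing bound on a family of bounded bridge number.

There is a good reason why the volume of the knot itself is missing
from this list. By tying successive summands at smaller and smaller
scales, one can realize the connected sum of any number of copies of a
fixed knot with bounded distortion \cite{bib:Gr, bib:OH}. Thus a
satellite knot can carry an arbitrarily complicated companion at no
cost, provided that the satellite operation is connected sum. This
leaves open whether a companion can be hidden in the same way in a
cable or a Whitehead double. For crossing number, Lackenby
\cite{bib:La2} proved that a satellite always controls its companion.
A curve of bounded distortion, however, may have unboundedly many
crossings in every projection, so his theorem says nothing about
distortion.

In this paper, we prove that the companion cannot be hidden. For a
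large class of patterns, which includes all patterns of winding number
at least two and all Whitehead doubles, a satellite of distortion
$\delta$ has a companion whose group admits a presentation of length
$O(\delta\log\delta)$ (Theorem~\ref{thm}). It follows that only
finitely many companions occur at bounded distortion, and that the
distortion is at least nearly linear in the volume of the companion
(Corollary~\ref{cor:finite}). For doubles of many alternating knots,
this determines the distortion up to a power of a logarithm
(Corollary~\ref{cor:sharp}).

\section{Main Results}
\label{sec:results}

Our results relate three things: the geometry of a curve, the group of
a knot, and the way a pattern sits in its solid torus. We take these
up in turn. All knot types are tame, and $S^3 = \rr^3\cup\{\infty\}$.

Let $\gamma\subset\rr^3$ be a rectifiable simple closed curve, and let
$d(x,y)$ be the length of the shorter arc of $\gamma$ between $x$ and
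$y$. The \textbf{distortion} of $\gamma$ is
\[
  \delta(\gamma) = \sup_{x\neq y} \frac{d(x,y)}{|x-y|},
\]
and the distortion $\delta(K)$ of a knot type $K$ is the infimum of
$\delta(\gamma)$ over its rectifiable representatives. One always has
$\delta(\gamma)\geq\pi/2$, so that $\log\delta(\gamma)$ is bounded
below by a positive constant.

The length of a finite group presentation is the sum of the word
lengths of its relators. The \textbf{presentation length} $\ell(J)$ of
a knot $J$ is the least length of a presentation of
$\pi_1(S^3\setminus J)$. We write $\Vol(J)$ for the sum of the volumes
of the hyperbolic pieces of the exterior of $J$, and $\det(J)$ for the
determinant of $J$.

A \textbf{pattern} is a knot $P$ in the interior of a solid torus $N$.
Its \textbf{winding number} $w(P)$ is its class in $H_1(N)\cong\zz$.
If $N$ is embedded in $S^3$, with any framing, as a tubular
neighborhood of a nontrivial knot $J$, then the image of $P$ is a
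\textbf{satellite} with \textbf{companion} $J$.

By a \textbf{wall} we mean a compact, connected, planar surface that
is properly embedded and locally flat in $N$ and does not separate
$N$. Meridian disks are the simplest examples. The \textbf{planar
wrapping number} $\omega(P)$ is the least number of points in which a
smooth wall transverse to $P$ meets $P$. It is at least $|w(P)|$ and
has the same parity. In particular, $\omega(P)\geq 2$ for every cable,
and we will check that the same is true of the Whitehead pattern. The
constant in our estimate depends on the pattern only through the
following quantity.

\begin{defn}
  Disjoint walls $W_1,\dots,W_k$ are \textbf{independent} if there are
  disjoint closed arcs $I_1,\dots,I_k$ of $P$ with $P\cap W_j\subset
  I_j$ for each $j$. The \textbf{independence number} $h(P)$ is the
  supremum of the sizes of independent families of walls.
\end{defn}

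Informally, $h(P)$ counts the places at which different stretches of
the pattern can follow the companion without help from one another.
For the pattern of a connected sum it is infinite, since one may take
any number of parallel meridian disks that each meet $P$ once. With
this notation, our main theorem reads as follows.

\begin{thm} \label{thm}
  Let $P$ be a pattern with $\omega(P)\geq 2$. Then $h(P)$ is finite,
  and $h(P)\leq 2$ if $w(P)\neq\pm1$. There is an absolute constant
  $C$ such that every satellite $K$ with pattern $P$ and companion $J$
  satisfies
  \[
    \ell(J) \leq C\, h(P)^2\, \delta(K)\log\delta(K).
  \]
\end{thm}

\noindent The connected sums described in Section~\ref{sec:intro} show
that the inequality can fail, for any constant in place of $Ch(P)^2$,
when $\omega(P)=1$.

Since presentation length controls many other invariants, we obtain
the following.

\begin{cor} \label{cor:finite}
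  Consider satellites $K$ whose patterns have $\omega\geq2$ and
  $w\neq\pm1$; these include all satellites with $|w|\geq 2$ and all
  Whitehead doubles.
  \begin{enumerate}
  \item For each $D$, only finitely many knots are companions of such
    satellites with $\delta(K)\leq D$.
  \item There is an absolute constant $C$ such that the companion $J$
    of any such satellite satisfies
    \[
      \Vol(J) + \log\det(J) \leq C\,\delta(K)\log\delta(K).
    \]
  \end{enumerate}
\end{cor}

The power of $\delta(K)$ in these estimates cannot be lowered.

\begin{cor} \label{cor:sharp}
  Let $J$ have a prime, twist-reduced alternating diagram with $c\geq
  30$ crossings and at least $c/10$ twist regions. If $K$ is the
  untwisted Whitehead double or the $(2,1)$ cable of $J$, then
  \[
    \frac{c}{C\log c} \leq \delta(K) \leq C\, c\log^5 c
  \]
  for an absolute constant $C$.
\end{cor}

For example, $J$ may be a two-bridge knot with Conway notation
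$(2,1,1,\dots,1,2)$. Its untwisted Whitehead double has bridge number
four, genus one, and trivial Alexander polynomial, while its
distortion is $c^{1+o(1)}$.

We do not know whether the logarithm in Theorem~\ref{thm} is needed.
Note also that presentation length is insensitive to long twist
regions: it is $O(\log n)$ for the $(2,n)$ torus knot. For such
companions the theorem shows that $\delta(K)$ tends to infinity, but
it is unlikely to give the correct rate.

\section{Proofs}
\label{sec:proofs}

The idea of the proof is to cut space into boxes and to see how they
divide the exterior of the companion. We first show that few boxes can
contain an essential loop of the companion torus. Subdividing just
those boxes leaves $O(h(P)^2\delta\log\delta)$ cells, none of which
carries any of the group of $J$. The faces of these cells then give a
presentation of that group, which we shorten by an elementary
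argument.

The use of boxes chosen by the coarea inequality, and of essential
loops on a torus to decide which boxes matter, comes from Pardon
\cite{bib:Pa}. The principle that parallel pieces of a surface cost
nothing goes back to Kneser and Haken. It was applied to presentations
by Delzant \cite{bib:De} and to companion tori by Lackenby
\cite{bib:La2}.

We start with the statements about patterns.

\begin{lem} \label{lem:walls}
  If $|w(P)|\geq2$, then $h(P)=1$. If $w(P)=0$ and $\omega(P)>0$, then
  $h(P)\leq2$. If $\omega(P)\geq2$, then $h(P)$ is finite. The
  Whitehead pattern has $\omega\geq 2$.
\end{lem}

\begin{proof}
  A wall represents a generator of $H_2(N,\df N)\cong\zz$. Hence $k$
  disjoint walls cut $N$ into $k$ components, arranged cyclically, and
  $\pm w(P)$ is the algebraic intersection number of $P$ with any one
  of them. Let $W_1,\dots,W_k$ be independent. Enlarge the arcs $I_j$
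  slightly, so that their endpoints lie on no wall.

  If $k\geq2$, then $I_1$ lies in $N\setminus W_2$, which is separated
  by $W_1$. The rest of $P$ misses $W_1$, so $|w(P)|\leq1$. This
  proves the first statement.

  Next suppose that $k=3$ and $\omega(P)>0$. Each $I_j$ meets $W_j$
  and no other wall, so it stays in the two components adjacent to
  $W_j$. The arc of $P$ between $I_j$ and $I_{j'}$ misses all three
  walls, and therefore lies in the unique component adjacent to both
  $W_j$ and $W_{j'}$. Thus the endpoints of $I_1$ lie in the two
  different components adjacent to $W_1$, and $|w(P)|=1$. This proves
  the second statement.

  For the third, double $N$ to obtain $S^1\times S^2$. The boundary
  curves of a wall are meridians or are inessential in $\df N$, so
  disjoint walls cap off to disjoint nonseparating spheres.
  Conversely, a nonseparating sphere that misses $P$, or is transverse
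  to it, can be isotoped in the complement of $P$ so as to meet the
  other solid torus in meridian disks, and it then meets $N$ in a
  wall. So every nonseparating sphere transverse to $P$ meets $P$ at
  least twice. In particular, the exterior of $P$ in $S^1\times S^2$
  is irreducible.

  Given $k\geq3$ independent walls, approximate them by smooth ones
  and cap them off. Among all systems of disjoint nonseparating
  spheres $S_1,\dots,S_k$ transverse to $P$, with $P\cap S_j\subset
  I_j$, choose one that meets $P$ in the fewest points. The punctured
  spheres are incompressible in the exterior of $P$, since a
  compression would split some $S_j$ into two spheres with fewer
  punctures, one of them nonseparating. Being nonseparating, they are
  also boundary-incompressible. If $k$ is large enough, Haken's
  finiteness theorem \cite[Chapter III]{bib:Ja} shows that two of
  them, say $S_j$ and $S_{j'}$, cobound a product region containing no
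  others. This gives at least two arcs of $P$ that run from $S_j$ to
  $S_{j'}$ and whose interiors miss all of the spheres. But $P$ meets
  every sphere, and does so within the disjoint arcs $I_1,\dots,I_k$.
  As $k\geq3$, there is at most one such arc, a contradiction.

  Finally, the Whitehead pattern lifts to a chain of closed curves
  $P_j$ in the universal cover $\tilde N=D^2\times\rr$, and $P_0$ and
  $P_1$ have linking number $\pm1$. If a wall missed the pattern, then
  one of its lifts $\tilde W$ would separate $P_0$ from $P_1$. On its
  own side of $\tilde W$, the curve $P_0$ is homologous to a cycle in
  $\tilde W$. Since $\tilde W$ is planar, that cycle is homologous in
  $\tilde W$ to a sum of curves on $\df\tilde N$, and these do not
  link $P_1$. This contradiction shows that $\omega>0$, and $\omega$
  is even because $w=0$.
\end{proof}

From now on, fix a satellite $K$ as in Theorem~\ref{thm} and a
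rectifiable representative $\gamma$ of finite distortion. Write
$\delta=\delta(\gamma)$ and $h=h(P)$. The letter $C$ denotes absolute
constants, which may change from line to line.

The satellite construction provides a torus $T\subset
S^3\setminus\gamma$ that bounds a solid torus $N$ containing $\gamma$
on one side and a copy $V$ of the exterior of $J$ on the other. By the
approximation theorems of \cite{bib:Mo}, we may take $T$ to be smooth.
Since $J$ is nontrivial and $\omega(P)>0$, the torus is incompressible
on both sides, and $\pi_1(T)$ injects into
$\pi_1(S^3\setminus\gamma)$. All of this remains true if $T$ is moved
by an isotopy supported away from $\gamma$. We call the resulting tori
\textbf{admissible}.

A \textbf{ball} will mean a closed round ball, a closed rectangular
box, or the closure of the complement of one of these in $S^3$, with
boundary in general position with respect to $T$. A ball $B$ is
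\textbf{heavy} if $T\cap B$ contains a loop that is essential in $T$,
and \textbf{light} otherwise. A ball that contains a heavy ball is
heavy.

We will use the following observation twice. If all curves of
$T\cap\df B$ are inessential in $T$, then the outermost disks that
they bound in $T$ are disjoint. The complement $T_0$ of these disks is
connected, carries $\pi_1(T)$, and lies on one side of $\df B$. The
part of $T$ on the other side lies in the disks.

\begin{lem} \label{lem:light}
  Let $T$ be an admissible torus.
  \begin{enumerate}
  \item A ball disjoint from $\gamma$ is light.
  \item If $B$ is light, then every loop in the interior of $B\cap V$
    is null-homotopic in $V$.
  \item If $B$ and $B'$ are disjoint heavy balls, then some component
    of $N\cap\df B$ is a wall.
  \end{enumerate}
\end{lem}

\begin{proof}
  The first statement holds because $\pi_1(T)$ injects into
  $\pi_1(S^3\setminus\gamma)$. For the second, contract the loop by a
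  singular disk in $B$ transverse to $T$. The outermost circles in the
  preimage of $T$ map to loops in $T\cap B$. These are null-homotopic
  in $T$, so the disk can be redefined inside them to take values in
  $T\subset V$.

  For the third, note that some curve of $T\cap\df B$ is essential in
  $T$. Otherwise, either $T_0$ lies outside $B$ and $B$ is light, or
  $T_0$ lies inside $B$ and $B'$ is light. Choose an essential curve
  that is innermost on $\df B$ among the essential curves. On its
  inner side lies a planar piece $W$ of $\df B$, cut out by $T$, all
  of whose other boundary curves are inessential in $T$. If $W$ lay in
  $V$, then the essential curve would be null-homotopic in $V$, which
  is impossible. So $W\subset N$. As $[\df W]\neq0$ in $H_1(T)$, the
  surface $W$ does not separate $N$.
\end{proof}

The next lemma is where distortion and the pattern interact. It says
that heavy balls can occur only in a few places and over a limited
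range of scales.

\begin{lem} \label{lem:few}
  Let $T$ be an admissible torus and let $a>0$.
  \begin{enumerate}
  \item The points of $\gamma$ that lie in heavy balls of diameter at
    most $a$ are covered by at most $h$ connected subsets of $\gamma$,
    each of length at most $4\delta a$.
  \item Let $B$ be a heavy ball of diameter at most $a$, and let
    $x\in\gamma\cap B$. Then there is an open round ball $U$ centered
    at $x$, of radius at most $(2\delta)^{h+2}a$, such that
    $S^3\setminus U$ is light.
  \end{enumerate}
\end{lem}

\begin{proof}
  Suppose that $x_0,\dots,x_h\in\gamma$ lie in heavy balls
  $B_0,\dots,B_h$ of diameter at most $a$, and that
  $d(x_j,x_{j'})>2\delta a$ for $j\neq j'$. Then $|x_j-x_{j'}|>2a$, so
  the balls are disjoint. Moreover, $\gamma\cap B_j$ lies in the arc
  of points $y$ with $d(x_j,y)\leq\delta a$, and these arcs are
  disjoint. Lemma~\ref{lem:light} now gives $h+1$ independent walls,
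  which is impossible. So a maximal set of such points at mutual
  distance greater than $2\delta a$ has at most $h$ elements, and the
  first statement follows.

  For the second, set $\rho_0=a$. For $1\leq j\leq h+2$, choose a
  radius $\rho_j$ strictly between $\delta\rho_{j-1}$ and
  $2\delta\rho_{j-1}$ such that the sphere $S_j$ of that radius about
  $x$ is transverse to $T$. Let $U$ be the open ball bounded by
  $S_{h+2}$, and suppose that $B'=S^3\setminus U$ is heavy. There are
  then walls $W\subset\df B$ and $W'\subset\df B'$, and $B'$ meets
  $\gamma$.

  The function $d(x,\cdot)$ is less than $\rho_1$ on $\gamma\cap B$,
  and greater than $\delta\rho_{h+1}$ on $\gamma\cap B'$. For $1\leq
  j\leq h+1$, it maps $\gamma\cap S_j$ into the interval
  $[\rho_j,\delta\rho_j]$, and these intervals are disjoint. The set
  where $\rho_1\leq d(x,\cdot)\leq\delta\rho_{h+1}$ therefore consists
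  of two arcs $Z$ and $Z'$, each of which misses $W\cup W'$.

  Now $N\setminus(W\cup W')$ has two components. Let $N_0$ be the one
  that does not contain $Z'$. Take a loop in $N$ that crosses each of
  $W$ and $W'$ once. Its part in $N_0$ runs from $W$ to $W'$, and so
  crosses $S_j$ an odd number of times for each $j\leq h+1$. Hence
  some component $W_j$ of $S_j\cap N_0$ is a wall. This wall misses
  $Z'$, so it meets $\gamma$ only in the subarc of $Z$ on which
  $\rho_j\leq d(x,\cdot)\leq\delta\rho_j$. The walls
  $W_1,\dots,W_{h+1}$ are thus independent, a contradiction.
\end{proof}

We next construct the boxes, which depend on $\gamma$ but not on $T$.
After a similarity, assume that $\gamma\subset(\frac14,\frac34)^3$.
Set $u_k=4^{-k}$. We define successively finer partitions of the unit
cube into axis-parallel \textbf{boxes of generation $\pmb{k}$}, with
side lengths between $u_k$ and $3u_k$ and hence with diameter at most
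$6u_k$. The only box of generation $0$ is the unit cube.

Given a box $B$ of generation $k$, divide each of its three side
lengths into at most five equal parts, of length between $\frac32
u_{k+1}$ and $\frac52 u_{k+1}$. Move each division point by at most
$\frac14u_{k+1}$, and slice $B$ by the perpendicular plane through it.
We call these slices the \textbf{cuts} of $B$, and the resulting boxes
its \textbf{children}. There are at most $12$ cuts and $125$ children.

Each cut may be placed anywhere in an interval of length $u_k/8$. By
the coarea inequality, for a set of positions of positive measure it
meets $\gamma$ in at most
\begin{equation} \label{eq:cut}
  16\,\len(\gamma\cap B)/u_k
\end{equation}
points. We choose such positions. By avoiding finitely many of them at
each step, we also arrange that $\gamma$ misses the edges of all
boxes. Since $\len(\gamma\cap B)\leq 12\delta u_k$, no cut meets
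$\gamma$ in more than $192\delta$ points.

Let $E_k$ be the union of the edges of the boxes of generation $k$, so
that $E_k\subset E_{k+1}$. A \textbf{$\pmb{k}$-vertex} is a point at
which $E_k$ is not locally a straight segment. A
\textbf{$\pmb{k}$-face} is a rectangle that is either the intersection
of two boxes of generation $k$, or a side of one such box lying in the
boundary of the unit cube. A $k$-face meets $E_k$ exactly in its
boundary, and is tiled by $(k+1)$-faces. Boxes of the same generation
have comparable sizes, so each has at most $C$ $k$-faces, and each
$k$-face contains at most $C$ $k$-vertices.

Only finitely many generations are relevant. As $\gamma$ is tame,
there is an $r>0$ such that, for every round ball $U$ of radius less
than $r$ centered on $\gamma$, the image of $\pi_1(U\setminus\gamma)$
in the knot group is cyclic. For such a ball, $S^3\setminus U$ is
never light: otherwise $T_0$ would lie in $U$, and the image would
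contain $\zz^2$. Fix $m$ with $6(2\delta)^{h+2}u_m<r$. By
Lemmas~\ref{lem:light} and~\ref{lem:few}, no box of generation $m$ is
heavy for any admissible torus.

We can now choose the torus. Among the admissible tori in general
position with respect to all boxes of generation at most $m$, fix one
for which
\[
  \bigl(|T\cap E_0|,\ |T\cap E_1|,\ \dots,\ |T\cap E_m|\bigr)
\]
is lexicographically least. If $F$ is a $k$-face with $k\leq m$, then
$T\cap F$ consists of arcs and circles. The arcs cut $F$ into disks,
which we call \textbf{chambers}. The \textbf{degree} of a chamber is
the number of arcs in its boundary. We have no bound on the number of
chambers, but almost all of them have degree two.

\begin{lem} \label{lem:chambers}
  The sum of the degrees of the chambers of $F$ that have degree at
  least three is at most $3|\gamma\cap F|+C$.
\end{lem}

\begin{proof}
  The chambers are the vertices of a tree whose edges are the arcs.
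  The sum in question is therefore at most three times the number of
  chambers of degree one. It suffices to show that every such chamber
  $\Delta$ contains a point of $\gamma$ or a $k$-vertex.

  Suppose that it contains neither. Then $\df\Delta$ consists of an
  arc $\alpha\subset T$ and a straight segment of $\df F$. A small
  neighborhood of $\Delta$ misses $\gamma$ and meets $E_k$ only in a
  slightly longer segment $\beta$. An isotopy supported in this
  neighborhood drags $\beta$ across $\Delta$ to an arc that runs just
  outside $\alpha$ and is disjoint from $T$. (Circles of $T\cap F$
  inside $\Delta$ do not interfere with this.)

  Applying the inverse isotopy to $T$ gives an admissible torus that
  meets $E_k$ in two fewer points. For $j<k$, the graph $E_j$ either
  contains $\beta$ or misses the neighborhood, so $|T\cap E_j|$ does
  not increase. After a small perturbation to restore general
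  position, this contradicts the choice of $T$.
\end{proof}

The cells mentioned at the start of this section come from subdividing
the heavy boxes and no others.

\begin{lem} \label{lem:complex}
  There is a finite set $\faces$ of faces of generation at most $m$,
  with union $X$, such that:
  \begin{enumerate}
  \item the interior of each face in $\faces$ is disjoint from the
    other faces in $\faces$;
  \item every component of $S^3\setminus X$ lies in a light ball;
  \item $|\faces|+|\gamma\cap X|\leq Ch^2\delta\log\delta$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The outside of the unit cube is light, since it misses $\gamma$. So
  the unit cube contains $T_0$ and is heavy. Let $n<m$ be the last
  generation that contains a heavy box. Applying Lemma~\ref{lem:few}
  to such a box gives an open round ball $U$, centered on $\gamma$ and
  of radius at most $\rho=6(2\delta)^{h+2}u_n$, whose complement is
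  light. Every heavy box meets $U$.

  Let $i$ be the largest positive integer with $u_i\geq\rho$, and let
  $i=0$ if there is none. Then $i\leq n$ and $u_{i+1}<\rho$, so
  \begin{equation} \label{eq:range}
    n-i+1\leq Ch\log\delta.
  \end{equation}
  At most $C$ boxes of generation $i$ meet $U$. If $i\geq1$, then
  $\rho\leq\frac14$, and these boxes cover $U$.

  Let $\boxes$ consist of the boxes of generation $i$ that meet $U$,
  together with the children of all heavy boxes of generation at least
  $i$. The parent of a heavy box is heavy, so $\boxes$ contains every
  heavy box of generation at least $i$. Let $X$ be the union of the
  boundaries of the boxes in $\boxes$. Let $\faces$ consist of the
  $k$-faces, for all $k$, that lie in the boundary of a box of
  generation $k$ in $\boxes$ and do not lie in any heavy box of
  generation $k$.

  A $k$-face that lies in a heavy box of generation $k\geq i$ is tiled
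  by $(k+1)$-faces on the children of that box. It follows by
  induction that the faces in $\faces$ tile $X$. If $F\in\faces$ is a
  $k$-face, then the boxes of generation $k$ on its two sides are
  light, and so contain no smaller boxes of $\boxes$. Thus $X$
  coincides with $F$ near each interior point of $F$, which proves
  (1).

  Consider a component of $S^3\setminus X$. If it lies in a box of
  $\boxes$, then the smallest such box is light. Otherwise it lies in
  $S^3\setminus U$ when $i\geq1$, and outside the unit cube when
  $i=0$. This proves (2).

  For (3), fix $k$ with $i\leq k\leq n$. By Lemma~\ref{lem:few}, the
  part of $\gamma$ in the heavy boxes of generation $k$ is covered by
  at most $h$ connected sets of length at most $24\delta u_k$. Every
  heavy box meets $\gamma$, and a set of diameter $u_k$ meets at most
  $C$ boxes of generation $k$. So there are at most $Ch\delta$ heavy
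  boxes of this generation. They overlap only in finitely many points
  of $\gamma$, so by (\ref{eq:cut}) their cuts contain at most
  $Ch\delta$ points of $\gamma$ in total.

  The rest of $X$ consists of the sides of at most $C$ boxes of
  generation $i$. Each side lies in a single earlier cut or in the
  boundary of the unit cube, and so contains at most $192\delta$
  points of $\gamma$. Summing over $k$ and using (\ref{eq:range})
  proves (3).
\end{proof}

The complex $X$ gives a presentation of $\pi_1(V)$ that may be very
long. To measure the part that matters, call a generator of a
presentation \textbf{frequent} if it and its inverse together occur at
least three times in the relators.

\begin{lem} \label{lem:presentation}
  The group $\pi_1(V)$ has a finite presentation in which the frequent
  generators occur at most $Ch^2\delta\log\delta$ times in total.
\end{lem}

\begin{proof}
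  Let $E$ be the union of the boundaries of the faces in $\faces$. Let
  $\verts$ be the set of points that are $k$-vertices on some $k$-face
  in $\faces$, so that $|\verts|\leq C|\faces|$. This set contains all
  corners of faces and all points where two nonparallel sides meet.
  Hence $X$ is a product along each component of $E\setminus\verts$.
  Any point lies on at most $12$ faces of $\faces$.

  Write $V^\circ$ for the interior of $V$. We call the components of
  $V^\circ\setminus X$ \textbf{pieces}, the components of the
  intersections of $V^\circ$ with the open faces \textbf{regions}, and
  the components of $V^\circ\cap(E\setminus\verts)$ \textbf{segments}.
  Let $\Gamma$ be the graph with a vertex in each piece and an edge
  passing through each region. Map it into $V$ in the obvious way.

  By Lemmas~\ref{lem:light} and~\ref{lem:complex}, two paths in a
  piece with the same endpoints are homotopic in $V$. Regions are
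  connected, so a generic loop in $V^\circ$ is homotopic to the edge
  path in $\Gamma$ that records the regions it crosses. Thus
  $\pi_1(\Gamma)\to\pi_1(V)$ is onto.

  A small loop around a segment is null-homotopic in $V$. It gives a
  relator in which each region adjacent to the segment occurs once.
  These relators normally generate the kernel. Indeed, a generic
  null-homotopy of an edge path misses $\verts$, and the preimage of
  $X$ in its domain is a graph whose interior vertices map to
  segments. This graph exhibits the path as a product of conjugates of
  the relators. After collapsing a maximal tree of $\Gamma$, we have a
  presentation of $\pi_1(V)$ whose generators are regions. Each occurs
  at most as often as there are segments in its boundary.

  A region enclosed by a circle of $T\cap F$ has no segments in its
  boundary. Any other region is the only one in its chamber that
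  reaches $\df F$. If the chamber has degree $t$ and contains $v$
  points of $\verts$, then the region has at most $t+v$ segments in
  its boundary. A frequent generator therefore has $t\geq3$, or else
  has $v\geq1$ and occurs at most $3v$ times. By
  Lemma~\ref{lem:chambers}, the total number of occurrences of
  frequent generators is at most
  \[
    \sum_{F\in\faces}\bigl(3|\gamma\cap F|+C+3|\verts\cap F|\bigr)
    \leq 3|\gamma\cap X|+C|\faces|.
  \]
  Lemma~\ref{lem:complex} completes the proof.
\end{proof}

It remains to remove the other generators, and this is pure algebra.

\begin{lem} \label{lem:tietze}
  Suppose that a group $G$ has a finite presentation in which the
  frequent generators occur $e$ times in total. Then $G$ has a
  presentation of length at most $e+2\dim H_1(G;\zz/2)$.
\end{lem}

\begin{proof}
  If a generator occurs exactly once, delete it along with its
  relator. If a generator occurs exactly twice, in two different
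  relators, solve the first for it, substitute in the second, and
  delete the generator and the first relator. Each move lowers the
  number of generators, and neither increases the number of
  occurrences of any remaining generator.

  When no move is possible, the frequent generators still occur at
  most $e$ times. Every other generator either does not occur or
  occurs twice in a single relator. Sending such a generator to $1$
  and all others to $0$ defines a homomorphism $G\to\zz/2$, and these
  homomorphisms are linearly independent. So there are at most $\dim
  H_1(G;\zz/2)$ such generators.
\end{proof}

Since $H_1(V;\zz/2)=\zz/2$, Lemmas~\ref{lem:presentation}
and~\ref{lem:tietze} give $\ell(J)\leq Ch^2\delta\log\delta$. Letting
$\delta(\gamma)$ tend to $\delta(K)$ and recalling
Lemma~\ref{lem:walls}, we obtain Theorem~\ref{thm}. The corollaries
follow by combining it with known results.

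\begin{proof}[Proof of Corollary~\ref{cor:finite}]
  For these patterns $h\leq2$, so $\ell(J)\leq
  C\delta(K)\log\delta(K)$. In a presentation of a knot group, at most
  one generator is absent from the relators, because the
  abelianization is $\zz$. Hence only finitely many knot groups have
  presentations of a given length. Only finitely many knot exteriors
  share a fundamental group \cite{bib:Sw}, and a knot is determined up
  to mirror image by its exterior \cite{bib:GL}. This proves (1).

  Agol and Liu \cite{bib:AL}, extending a theorem of Cooper
  \cite{bib:Co}, showed that $\Vol(J)$ is at most $\pi$ times the
  length of any presentation of the group of $J$. (They subtract two
  from the length of each relator, which only strengthens the
  inequality.)

  For the determinant, take a shortest presentation, with relators of
  lengths $l_j\geq1$, and evaluate its Alexander matrix at $t=-1$. The
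  entries in the $j$th row have absolute values summing to at most
  $l_j$. Since $\det(J)$ is nonzero and is the greatest common divisor
  of certain minors of this matrix, we have $\det(J)\leq\prod
  l_j\leq2^{\ell(J)}$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
  The knot $J$ is hyperbolic \cite{bib:Me}. Lackenby \cite{bib:La1}
  showed that $\Vol(J)\geq v_3(t-2)/2$, where $t$ is the number of
  twist regions and $v_3$ is the volume of the regular ideal
  tetrahedron. Thus $\Vol(J)\geq c/C$, and the lower bound follows
  from Corollary~\ref{cor:finite}.

  For the upper bound, note that $K$ has a diagram with at most $6c+2$
  crossings. Diao, Ernst, Por, and Ziegler \cite{bib:DEPZ} showed that
  a knot with a diagram of $n$ crossings has ropelength $O(n\log^5
  n)$, and distortion is at most a constant multiple of ropelength
  \cite{bib:KS}.
\end{proof}

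\end{document}
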